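# Square function and restriction estimates beyond quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the reverse square function conjecture and Stein's restriction conjecture for compact $C^2$ hypersurfaces with definite second fundamental form, in every dimension. We also prove the restriction conjecture for every smooth compact surface in $\mathbb R^3$ with nonvanishing Gaussian curvature, including the hyperbolic paraboloid. The main new tool is a Loomis–Whitney inequality for quaternionic plurisuperharmonic weights.

## 1. Introduction

Guth, Maldague and Oh [GMO1] studied small cap decoupling for the paraboloid and observed that the endpoint of their conjecture is the restriction conjecture. This paper treats that endpoint, and the stronger square function estimate, for general curved surfaces.

Put $d=n-1$ and $p_n=2n/(n-1)$. Points are $z=(x,t)\in\mathbb R^d\times\mathbb R$, and frequencies are $(\xi,\sigma)$.

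Let $0<\delta\le1$ and $\Lambda\ge n$. Let $h\in C^2(\mathbb R^d)$ satisfy
$$\Lambda^{-1}I\le D^2h\le\Lambda I,\qquad |\nabla h(0)|\le\Lambda.\tag{1}$$
A *$(\delta,\Lambda)$-family* is a finite family of functions $F_\theta\in L^2(\mathbb R^n)$ such that, for some such $h$,
$$\operatorname{supp}\widehat F_\theta\subset\{|\xi-c_\theta|\le\Lambda\delta,\ |\sigma-h(\xi)|\le\Lambda\delta^2\}.$$
Here $|c_\theta|\le\Lambda$, and each $\delta$-ball contains $c_\theta$ for at most $\Lambda$ indices $\theta$.

**Theorem A.** For $n\ge2$, $2\le p\le p_n$, $\epsilon>0$ and every $(\delta,\Lambda)$-family,
$$\Big\|\sum_\theta F_\theta\Big\|_p\le C_{n,p,\Lambda,\epsilon}\,\delta^{-\epsilon}\Big\|\Big(\sum_\theta|F_\theta|^2\Big)^{1/2}\Big\|_p .$$

**Theorem B.** Let $S\subset\mathbb R^n$ be a compact hypersurface, possibly with boundary. Suppose that either

1. $S$ is $C^2$ with definite second fundamental form, or
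2. $n=3$ and $S$ is $C^\infty$ with nonvanishing Gaussian curvature.

Then $\|\widehat{f\,dS}\|_{L^p(\mathbb R^n)}\le C_{S,p}\|f\|_{L^p(S)}$ for every $p>p_n$.

**Corollary C.** Let $h$ be smooth and satisfy (1), and let $\chi\in C_c^\infty(\mathbb R^n)$. The Bochner–Riesz multiplier $\chi(\xi,\sigma)(\sigma-h(\xi))_+^\lambda$ is bounded on $L^p$ whenever $\lambda>\max(0,\,n|\frac12-\frac1p|-\frac12)$.

These are the conjectured ranges.

### Previous results

*Elliptic quadrics.* OpenAI [O] proved the local smoothing conjecture for the Euclidean wave equation in all dimensions; see also the exposition [E]. This gives the restriction conjecture for the sphere and the elliptic paraboloid. Square function estimates for round cones and elliptic quadrics were then deduced from OpenAI's work, by Temur [Te] in low dimension and in [S] in all dimensions. Those arguments use energy estimates for the wave equation.

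*General positively curved hypersurfaces.* Wang and Wu [WW] proved restriction for $p>22/7$ when $n=3$, and for $p>2+\frac{28}{11n}+O(n^{-2})$ in general. See [W] for the exponents in intermediate dimensions.

*Negatively curved surfaces in $\mathbb R^3$.* The range $p>13/4$ is due to Buschenhenke, Müller and Vargas [BMV]. The best exponent I know is $22/7$, proved for the hyperbolic paraboloid by Demeter and Wu [DW].

To my knowledge, the results above are new beyond elliptic quadrics. I make no priority claim for positive curvature when $n\le3$: the plane is classical, and $n=3$ may overlap with OpenAI's three-dimensional work of September 2026. I do not treat indefinite signature for $n\ge4$, or the intermediate small cap exponents of [GMO1].

### Method

The idea of building weights from a quaternionic Monge–Ampère equation is due to [O]. Proposition 1 is a version of that idea, proved here in full.

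The new step is a Loomis–Whitney inequality for these weights (Section 3), which involves no evolution equation. It gives a weighted broad estimate for arbitrary surfaces (Section 4). The Bourgain–Guth argument [BG] can then be run in weighted $L^2$. The narrow case loses no power of the scale, because the class of weights is preserved by affine maps and by restriction to hyperplanes.

No result of [O] is assumed. The substantial external inputs are Alesker's results (Q1)–(Q3) below and Tao's $\epsilon$-removal lemma.

### Notation

$B$ is the unit ball. Implicit constants may depend on $n,p,\Lambda,\epsilon$.

Fix $\eta\sim(1+|z|)^{-5n}$ with $\operatorname{supp}\hat\eta\subset B$, and put $\eta_r=r^{-n}\eta(\cdot/r)$. For a tiling by cubes $Q$ of side $L$, the $\phi_Q$ are translates of one Schwartz function adapted to scale $L$. They satisfy $|\phi_Q|\ge1$ on $Q$ and $\operatorname{supp}\hat\phi_Q\subset L^{-1}B$.

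## 2. The weights

### Background

Let $\mathbb H$ be the quaternions. A continuous real function $u$ on an open subset of $\mathbb H^n$ is *plurisuperharmonic* if $q\mapsto u(b+aq)$ is superharmonic for all $a,b\in\mathbb H^n$. For smooth $u$ this means
$$Hu(a):=\Delta_q\,u(b+aq)|_{q=0}\le0 .$$
The form $Hu$ is given by a hyperhermitian matrix, the quaternionic Hessian. We use three facts.

* **(Q1)** [A1] The Moore determinant is a homogeneous polynomial of degree $n$ on hyperhermitian matrices. It equals the usual determinant on real diagonal matrices. Its polarization $\det(A_1,\dots,A_n)$ is nonnegative when all $A_i\ge0$.
* **(Q2)** [A1] For smooth real $u_0,\dots,u_n$ with $u_0$ compactly supported,
$$\int u_0\det(Hu_1,Hu_2,\dots,Hu_n)=\int u_1\det(Hu_0,Hu_2,\dots,Hu_n).$$
* **(Q3)** [A2] Let $f>0$ be smooth on a closed Euclidean ball in $\mathbb H^n$. There is a smooth plurisuperharmonic $u$ on the closed ball, zero on the boundary, with $\det(-Hu)=f$.

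### The class $\mathcal W_n$

Let $\mathbb I\cong\mathbb R^3$ be the imaginary quaternions, and identify $\mathbb R^n$ with $\mathbb R^n\mathbf i\subset\mathbb I^n$. Let $\mathcal W_n$ be the set of bounded continuous $W:\mathbb I^n\to(0,\infty)$ such that $W\circ\operatorname{Im}$ is plurisuperharmonic.

The class is closed under translation, mollification, minima, and powers $W^\alpha$ with $0<\alpha\le1$. Pullback by a real linear map $\mathbb R^k\to\mathbb R^n$, extended to $\mathbb I^k\to\mathbb I^n$, sends $\mathcal W_n$ into $\mathcal W_k$.

For smooth functions of $Y\in\mathbb I^n$, the operator $W\mapsto HW(a)$ is the polynomial $|\sum_i\bar a_i\zeta_i|^2$ evaluated at $\zeta_i=\nabla_i$, the gradient in $Y_i$. For $a\in\mathbb I^n$ this gives
$$HW(a)=\sum_i|a_i|^2\Delta_iW+\sum_{i\ne j}\big[(a_i\cdot\nabla_i)(a_j\cdot\nabla_j)+(a_i\times\nabla_i)\cdot(a_j\times\nabla_j)\big]W.\tag{2}$$
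In particular, every $W\in\mathcal W_n$ is superharmonic in each $Y_i$, and hence on $\mathbb R^{3n}$.

The function $(R^2+|Y|^2)^{-1/2}$ belongs to $\mathcal W_n$. Indeed, its Hessian is a positive multiple of $|\sum\bar a_iY_i|^2-|a|^2(R^2+|Y|^2)\le0$.

For a symmetric convex body $U\subset\mathbb R^n$, put $U^\sharp=U\mathbf i+U\mathbf j+U\mathbf k$ and
$$W_U(z)=\inf_{z+U^\sharp}W,\qquad w_r=W_{rB},\qquad w=w_1 .$$
We call $w$ the *weight of $W$*.

**(W1)** $W_U(z)$ is comparable to the average of $W$ over $z+U^\sharp$. To see this, make $U$ comparable to $B$ by a linear map and use the mean value inequality. Consequently,
$$W_{U'}\le W_U\lesssim(|U'|/|U|)^3W_{U'}\quad\text{if }U\subset U',$$
$$W_U(z)\lesssim j^{3n}W_U(z')\quad\text{if }z-z'\in jU,\ j\ge1.$$
In particular $w_r*\eta_r\sim w_r$.

**(W2)** The restriction of $w$ to an affine hyperplane is comparable to the weight of a member of $\mathcal W_{n-1}$. To see this, mollify $W$ at unit scale, restrict it, and use (W1).

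### Majorants

A *step function* will mean a nonzero finite sum $V=\sum V_Q1_Q$ over unit lattice cubes, with $V_Q\ge0$.

**Proposition 1.** For every step function $V$ there is $W\in\mathcal W_n$ such that $w\ge V$ and
$$\|w\|_{L^n(P)}\lesssim(\log L)\|V\|_n$$
for every cube $P$ of side $L\ge2$.

*Proof.* Write points of $\mathbb H^n$ as $s+Y$, with $s$ the real part. Let $z_Q\in\mathbb I^n$ be the centre of $Q$. Fix $0\le\chi\in C_c^\infty(\mathbb I^n)$ equal to $1$ for $|Y|\le10n$. For large $T$, let $u=u_T\ge0$ be the solution from (Q3) on the ball of radius $T$, with
$$f=T^{-4n}+\sum_Q(9V_Q)^n\chi(Y-z_Q).$$
Then $\int f\lesssim T^n\|V\|_n^n+1$.

*Lower bound.* Let $b=s+z_Q$ with $|s|\le T/2$, and let $\Pi(q)=V_Q(100n^2-|q-b|^2)$. At an interior minimum of $u-\Pi$ in $\{|q-b|\le10n\}$, we would have $0\le-Hu\le8V_QI$. This contradicts $f>(8V_Q)^n$. So $u\ge\Pi$ on that ball, and $u\ge V_Q$ for $|q-b|\le9n$.

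*Upper bound.* We use Błocki's integration by parts [Bł]. We may assume that $P$ is axis-parallel. Let $0\le\chi_i\le1$ be smooth on $\mathbb I$, equal to $1$ within distance $10$ of the $i$-th side of $P$, and zero beyond distance $11$. Its Newtonian potential $\psi_i$ satisfies $0\le\psi_i\lesssim\log L$. Put $\Psi=\sum\psi_i(Y_i)$, so that $-H\Psi=\operatorname{diag}(\chi_i(Y_i))$. Let
$$I_k=\int u^k\det\big((-H\Psi)^{[k]},(-Hu)^{[n-k]}\big),$$
where the brackets indicate repeated arguments.

Let $g$ be smooth, convex, nondecreasing and zero near $0$. Then $g(u)$ has compact support, and $-H(g(u))\le g'(u)(-Hu)$. Let $\cdots$ denote any $n-1$ arguments chosen from $-H\Psi$ and $-Hu$. By (Q2) and (Q1),
$$\int g(u)\det(-H\Psi,\cdots)\le\|\Psi\|_\infty\int g'(u)\det(-Hu,\cdots).$$
Letting $g'(t)$ increase to $kt^{k-1}$ gives $I_k\le k\|\Psi\|_\infty I_{k-1}$. Hence
$$\int u^n\prod_i\chi_i(Y_i)=I_n\lesssim(\log L)^n\,(T^n\|V\|_n^n+1).\tag{3}$$

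*The limit.* Mollify $\min(u_T,\max V)$ at unit scale, and average its translates by real vectors $s$ with $|s|\le T/4$. The resulting functions are plurisuperharmonic on the ball of radius $T/2$. Their derivatives of each order are bounded uniformly in $T$, and their first derivatives in $s$ are $O_V(1/T)$.

A subsequence therefore converges locally uniformly to a plurisuperharmonic function $W(Y)$. The lower bound gives $w\ge V$, and the minimum principle gives $W>0$. By (3) and Jensen's inequality, the integral of $W^n$ over $P+B^\sharp$ is $\lesssim(\log L)^n\|V\|_n^n$. Now use (W1). ∎

### A product inequality

For a box $q$ with centre $z$, write $W(q)=W_{q-z}(z)$. Let $Q_0=[0,1]^n$.

**Lemma 2.** Let $N,\Gamma\ge1$. Divide the $i$-th side of $Q_0$ into dyadic intervals of length $\delta_i\ge2^{-N}$, and let $q(y)$ be the resulting box containing $y$. Let $f_i$ be constant on these intervals, with $0\le f_i\le\Gamma$ and $\int f_i\le1$. Then, for $W\in\mathcal W_n$,
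$$\int_{Q_0}W(q(y))\prod_if_i(y_i)\,dy\lesssim\Gamma N\,W(Q_0).$$

The point is that $\Gamma$ appears only to the first power. The proof is modelled on Demailly's Lelong–Jensen formula [D].

*Proof.* We may assume that $W$ is smooth. Replace $f_i$ by $f_i+1$. Spread the mass of $f_i$ on each interval smoothly over the cube in $\mathbb I$ with the same centre and side. This gives a density $\mu_i\lesssim\Gamma\delta_i^{-2}$ of total mass between $1$ and $2$. It suffices to bound $\int W\prod\mu_i(Y_i)\,dY$.

Let $u_i$ be the Newtonian potential of $\mu_i$, so that $-\Delta u_i=\mu_i$. Summing a harmonic series gives $u_i\lesssim\Gamma N$. There is an absolute $c>0$ such that $u_i>3c$ for $|Y_i|\le10$. For $|Y_i|\ge10$ we have $u_i+|\nabla u_i|\lesssim|Y_i|^{-1}$.

Fix a smooth concave $\psi$ with $\psi'=1$ on $(-\infty,-c]$ and $\psi'=0$ on $[c,\infty)$. For $r>c$, define compactly supported functions of $Y_i$ by
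$$g_i=-\psi''(u_i-r),\qquad v_i=g_i\nabla u_i,$$
$$\omega_i=-\Delta[\psi(u_i-r)]=\psi'(u_i-r)\mu_i+g_i|\nabla u_i|^2.$$
Then $g_i,\omega_i\ge0$ and $|v_i|^2\le g_i\omega_i$, and $v_i$ is a gradient. Also $\partial_r\omega_i=-\operatorname{div}v_i$ and $\partial_r^2\omega_i=\Delta g_i$.

Put $\Phi(r)=\int W\prod\omega_i\ge0$. Integration by parts gives
$$\Phi''=\sum_i\int(\Delta_iW)\,g_i\prod_{k\ne i}\omega_k+\sum_{i\ne j}\int(v_i\cdot\nabla_i)(v_j\cdot\nabla_j)W\prod_{k\ne i,j}\omega_k .$$

Take $a_i=v_i/\omega_i$ in (2), with $a_i=0$ where $\omega_i=0$, and integrate against $\prod\omega_k$. The cross-product terms vanish, because $v_i$ is curl-free and so $\int v_i\times\nabla\varphi\,dY_i=0$ for every smooth $\varphi$. Since $\Delta_iW\le0$ and $|a_i|^2\omega_i\le g_i$, we obtain
$$\Phi''\le\int HW(a)\prod_k\omega_k\le0 .$$

Thus $\Phi$ is concave and nonnegative on $(c,\infty)$. Hence $\Phi(r)\le(r/c)\Phi(2c)$ for $r\ge2c$.

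At $r=C\Gamma N$ we have $\omega_i=\mu_i$. At $r=2c$ the $\omega_i$ are uniformly bounded and supported in a fixed ball, so $\Phi(2c)\lesssim W(Q_0)$ by (W1). ∎

Take $f_i=1$ in coordinates that diagonalize the John ellipsoids of two convex bodies. This gives a third property of the weights.

**(W3)** If $U\subset U'\subset KU$, the average of $W_U$ over $z+U'$ is $\lesssim\log(2K)\,W_{U'}(z)$.

Suppose also that $\hat G$ is supported in a translate of a fixed dilate of the polar body of $U'$. Then
$$\int|G|^2W_U\lesssim\log(2K)\int|G|^2W_{U'}.\tag{4}$$
Indeed, $|G|^2\lesssim|G|^2*k$ for an $L^1$-normalized kernel $k$ that decays rapidly off $U'$, and (W1) controls the tails.

## 3. A weighted Loomis–Whitney inequality

Let $K=2^N$ and divide $Q_0$ into $K^n$ equal cells. An *$i$-row* is a line of $K$ cells in the $i$-th coordinate direction.

**Lemma 3.** Let $W\in\mathcal W_n$ and let $X$ be a nonempty set of cells. There are a cell $q\in X$ and a row $\varrho\ni q$ such that
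$$W(q)\,\#(X\cap\varrho)\lesssim_\epsilon K^{1+\epsilon}W(Q_0).$$

For product sets this is Lemma 2. In general we refine the coordinates with random delays, so that digits revealed at the same step are nearly independent.

*Proof.* Logarithms are to base $2$. Let $\nu$ be the uniform probability density on $X$. For $b\in\{0,\dots,N\}^n$, let $q_b(y)$ be the dyadic box with sides $2^{-b_i}$ that contains $y$. Let $\nu_b(y)$ be the average of $\nu$ on this box.

*Step 1: a typical point.* For $b\le b'$, let $b^i$ be $b$ with its $i$-th entry replaced by $b_i'$, and put $f_i=\nu_{b^i}/\nu_b$. Consider the functions
$$\frac{\nu_b}{\nu_{b'}},\qquad \frac{\nu_b\,\nu_{b'}}{\nu_{b\wedge b'}\,\nu_{b\vee b'}},\qquad \frac{W(q_{b'})}{W(q_b)}\cdot\frac{\nu_b\prod f_i}{\nu_{b'}\max(1,f_1,\dots,f_n)}.\tag{5}$$
In the first and third we take $b\le b'$. In the second, $b$ and $b'$ are arbitrary.

The first function has $\nu$-expectation at most $1$. So does the second, because on each $(b\wedge b')$-box the functions $\nu_b$ and $\nu_{b'}$ depend on disjoint sets of coordinates.

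The third has expectation $O(N^2)$. Indeed, on a $b$-box, $f_i$ depends only on $y_i$, has mean $1$, and is at most $K$. Split the box into the regions $\Gamma\le\max(1,f_1,\dots,f_n)<2\Gamma$, with $\Gamma$ dyadic. Then apply Lemma 2, rescaled, to the functions $f_i1_{f_i<2\Gamma}$.

There are $O(N^{2n})$ functions in (5). By Markov's inequality, at some point $y$ of $X$ all of them are at most $2^E$, where $0\le E\lesssim\log(2N)$. Fix this $y$.

*Step 2: choice of scales.* Let
$$G_i(k)=\log\frac{\nu_{(N,\dots,k,\dots,N)}(y)}{\nu_{(N,\dots,0,\dots,N)}(y)},$$
where $k$ and $0$ are in position $i$. Then $G_i(0)=0$, $G_i(k+1)\le G_i(k)+1$ and $G_i(k)\le G_i(N)$. The density of $X$ in the $i$-row through $y$ is $2^{-G_i(N)}$. Put $G=\max_iG_i(N)\le N$.

Let $M=\lceil N^{1/3}\rceil$ and $J=M^2$. Set $k_i(j)=0$ for $j\le0$ and $k_i(j)=N$ for $j\ge J$. For $0<j<J$, let $k_i(j)$ be the least $k$ with $G_i(k)\ge jG/J$, or $N$ if there is none. Then $k_i$ is nondecreasing, and
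$$G_i(k_i(j+1))-G_i(k_i(j))\le G/J+1 .$$

For $j\in\mathbb Z^n$ let $b(j)=(k_i(j_i))_i$, and put
$$\ell(j)=\log\nu_{b(j)}(y),\qquad a(j)=\log W(q_{b(j)}(y)).$$
Write $\partial_i\ell(j)=\ell(j+e_i)-\ell(j)$ and $\alpha=G/J+1+2E$. The first two bounds from (5) give
$$-E\le\partial_i\ell\le\alpha-E.\tag{6}$$
For the upper bound, the second function in (5) lets us raise all other coordinates of $b$ to $N$ at the cost $E$.

With $\mathbf 1=(1,\dots,1)$, the third bound from (5) now gives
$$a(j+\mathbf 1)-a(j)\le\alpha+\ell(j+\mathbf 1)-\ell(j)-\sum_i\partial_i\ell(j)=\alpha+\sum_{i<l}\partial_l\partial_i\ell(j+e_1+\dots+e_{i-1}).\tag{7}$$

*Step 3: random delays.* Put $j=t\mathbf 1-o$, with $o$ uniform in $\{0,\dots,M-1\}^n$. The average of $\partial_l\partial_i\ell$ over $o_l$ telescopes, so by (6) it is at most $\alpha/M$.

Sum (7) over $0\le t<J+M$. For every $o$, the left sides add up to $\log(W(q)/W(Q_0))$, where $q$ is the cell containing $y$. Averaging in $o$ gives
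$$\log\frac{W(q)}{W(Q_0)}\le(J+M)\Big(1+\frac{n^2}M\Big)\alpha\le G+O\big(N^{2/3}\log(2N)\big).$$
Take for $\varrho$ the row through $q$ in which $X$ has density $2^{-G}$. ∎

**Proposition 4.** For $W\in\mathcal W_n$, the cells can be partitioned into sets $X_1,\dots,X_n$ such that every $i$-row $\varrho$ satisfies
$$\sum_{q\in X_i\cap\varrho}W(q)\lesssim_\epsilon K^{1+\epsilon}W(Q_0).$$

*Proof.* By (W1), the values $W(q)$ fall into $O(N)$ dyadic classes. Treat each class separately. Apply Lemma 3 to its unassigned cells. If the lemma gives an $i$-row, assign all unassigned cells of the class in that row to $X_i$. Repeat until no cells remain. Each row is chosen at most once per class, and distinct $i$-rows are disjoint. ∎

## 4. The broad estimate

For a unit vector $v$, call a set $S$ *$(v,K,R)$-flat* if $|\zeta\cdot v|\le|\zeta|/K+1/R$ for all $\zeta\in S-S$.

Given finitely many $F_\gamma\in L^2$ and unit vectors $v_\gamma$, define, following Guth [G],
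$$\operatorname{Br}(z)=\min_{e_1,\dots,e_A\in S^{n-1}}\ \max\big\{|F_\gamma|^2*\eta(z):\ |v_\gamma\cdot e_a|>\kappa\text{ for all }a\big\}.$$
An empty maximum is $0$.

**Proposition 5.** For each $\epsilon>0$ there is $A=A(n,\epsilon)$, and for each $0<\kappa<1$ there is $K=K(n,\epsilon,\kappa)$, with the following property. If $R\ge1$ and each $\operatorname{supp}\widehat F_\gamma$ is $(v_\gamma,K,R)$-flat, then for all $W\in\mathcal W_n$,
$$\int\operatorname{Br}\cdot w\le CR^\epsilon\sum_\gamma\int|F_\gamma|^2w_R .$$
The constant $C$ depends only on $n,\epsilon,\kappa$ and the number of indices $\gamma$.

*Proof.* Take an integer $m\ge n+9n^2/\epsilon$, and let $A=2^m$.

Suppose $\operatorname{Br}(z)>0$, and choose indices $\gamma_1,\dots,\gamma_m$ successively. At each stage, take a unit vector orthogonal to each set of at most $n-1$ previously chosen vectors $v_{\gamma_i}$. This gives at most $A$ vectors $e$. So there is a $\gamma$ with $|F_\gamma|^2*\eta(z)\ge\operatorname{Br}(z)$ and $|v_\gamma\cdot e|>\kappa$ for all of them.

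Any $n$ of the resulting $m$ directions have determinant at least $\kappa^{n-1}$ in absolute value. It therefore suffices to fix such an $m$-tuple $(F_i,v_i)$ and bound $\mathcal I(1)$, where
$$\mathcal I(r)=\int w_r\prod_{i=1}^m\rho_{i,r}^{1/m},\qquad\rho_{i,r}=|F_i|^2*\eta_r.$$
We claim that, for $K$ a power of $2$ and $Kr\le R$,
$$\mathcal I(r)\le C_1K^{2\epsilon/3}\,\mathcal I(Kr),\qquad C_1=C_1(n,\epsilon,\kappa).\tag{8}$$

Let $Q$ be a cube of side $Kr$, and let $\bar w$ be the value of $w_{Kr}$ at its centre. For each set of $n$ indices, apply Proposition 4 to a parallelepiped of size $\sim_\kappa Kr$ that contains $Q$ and has those $n$ edge directions. Let $X_i\subset Q$ be the union of all the parts assigned to direction $v_i$. Each point of $Q$ lies in all but at most $n-1$ of the sets $X_i$.

Put $g_i=w_r1_{X_i}+\bar w$ on $Q$. Since $w_r\lesssim K^{3n}\bar w$ there, we have
$$w_r\lesssim K^{3n^2/m}\prod_ig_i^{1/m}.$$
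By Proposition 4 and (W1), every line $L$ parallel to $v_i$ satisfies
$$\frac1{Kr}\int_{L\cap Q}g_i\lesssim_\kappa K^{\epsilon/3}\bar w .$$

By flatness, $\hat\rho_{i,r}$ is supported in $\{|\zeta\cdot v_i|\le2/(Kr)\}$. Put $\omega_Q=(1+\operatorname{dist}(\cdot,Q)/Kr)^{-5n}$. On each such line,
$$\sup_{L\cap Q}\rho_{i,r}\lesssim\frac1{Kr}\int_L\rho_{i,r}\,\omega_Q.$$
Integrating over the lines gives
$$\int_Q\rho_{i,r}\,g_i\lesssim_\kappa K^{\epsilon/3}\bar w\int\rho_{i,r}\,\omega_Q\lesssim K^{\epsilon/3}\bar w\,|Q|\inf_Q\rho_{i,Kr}.$$
Hölder's inequality and summation over $Q$ prove (8).

Choose $K$ with $K^{\epsilon/3}\ge C_1$, and iterate until $R/K<r\le R$. At that scale, $\mathcal I(r)\le\sum_i\int\rho_{i,r}w_r\lesssim_K\sum_i\int|F_i|^2w_R$. ∎

## 5. Positive curvature

**Theorem 6.** For $n\ge1$, every $W\in\mathcal W_n$ and every $(\delta,\Lambda)$-family,
$$\int\Big|\sum_\theta F_\theta\Big|^2w\le C_{n,\Lambda,\epsilon}\,\delta^{-\epsilon}\sum_\theta\int|F_\theta|^2w .$$

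*Proof.* We induct on $n$. For $n=1$ the family has at most $\Lambda$ members.

Let $n\ge2$, and let $D(\delta)$ be the best constant for the given $\Lambda$. Cauchy–Schwarz gives $D(\delta)\lesssim\delta^{-d}$. Take a small $\kappa$, to be chosen below, and take $A,K$ from Proposition 5. We may assume that $\delta$ is small in terms of $\kappa$ and $K$.

Tile $\mathbb R^d$ by cubes $\tau$ of side $\kappa$, with centres $c_\tau$. Subdivide them into cubes $\gamma$ of a fixed side much smaller than $1/(\Lambda K)$. Let $F=\sum F_\theta$, and define $F_\tau$ and $F_\gamma$ by summing over $c_\theta\in\tau$ and $c_\theta\in\gamma$. Let $v_\gamma$ be the unit normal to the graph of $h$ above the centre of $\gamma$.

*The broad part.* The set $\operatorname{supp}\widehat F_\gamma$ is $(v_\gamma,K,1/\delta)$-flat. Also, $w_{1/\delta}$ is comparable to a function with Fourier support in $\delta B$. So Proposition 5 and orthogonality give
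$$\int\operatorname{Br}\cdot w\lesssim_\kappa\delta^{-\epsilon}\sum_\theta\int|F_\theta|^2w_{1/\delta}\le\delta^{-\epsilon}\sum_\theta\int|F_\theta|^2w.\tag{9}$$

Tile $\mathbb R^n$ by cubes $Q$ of side $\kappa^{-2}$. For each $Q$, choose $e_1,\dots,e_A$ attaining $\operatorname{Br}$ at its centre. Call $\tau$ *narrow* if it contains a $\gamma$ with $|v_\gamma\cdot e_a|\le\kappa$ for some $a$, and assign $\tau$ to one such $a$. Since $\operatorname{Br}$ varies by a factor $O_\kappa(1)$ on $Q$,
$$|F_\tau|^2\lesssim_\kappa\operatorname{Br}\quad\text{on }Q\text{, if }\tau\text{ is not narrow}.\tag{10}$$

*The narrow part.* Suppose some $\tau$ is assigned to $a$. Then $e_a$ is proportional to a vector $(u,c)$ with $|u|=1$ and $|c|\lesssim1$, and every $\tau$ assigned to $a$ satisfies
$$|\partial_uh(c_\tau)-c|\lesssim\kappa.\tag{11}$$

Write $\xi=su+r$ with $r\perp u$. Let $s(r)$ solve $\partial_uh=c$, and put
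$$\tilde h(r)=h(s(r)u+r)-cs(r).$$
The function $s(r)$ is Lipschitz. The Hessian of $\tilde h$ is a Schur complement of $D^2h$, so it lies between $\Lambda^{-1}I$ and $\Lambda I$. On the Fourier support of $\phi_QF_\tau$ we have $|s-s(r)|\lesssim\kappa$, and therefore
$$\sigma-cs=\tilde h(r)+O(\kappa^2).$$

On a hyperplane $\{x\cdot u+ct=\text{const}\}$, the frequency variables are $(r,\sigma-cs)$. So the restrictions of these functions $\phi_QF_\tau$ form a $(\kappa,\Lambda')$-family in dimension $n-1$, with $\Lambda'=\Lambda'(n,\Lambda)$. Apply (W2) and the induction hypothesis, and integrate over the parallel hyperplanes:
$$\int_Q\Big|\sum_{\tau\text{ assigned to }a}F_\tau\Big|^2w\lesssim\kappa^{-\epsilon/2}\sum_\tau\int|\phi_QF_\tau|^2w.\tag{12}$$

*Rescaling.* Let
$$U_\tau=\{\kappa^2|x+t\nabla h(c_\tau)|^2+\kappa^4t^2\le1\}.\tag{13}$$
Parabolic rescaling maps $U_\tau$ to $B$. After a modulation, it turns $(F_\theta)_{c_\theta\in\tau}$ into a $(\delta/\kappa,\Lambda)$-family, with the same $\Lambda$. By (4), the affine invariance of $\mathcal W_n$, and $W_{U_\tau}\le w$,
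$$\int|F_\tau|^2w\lesssim\log(1/\kappa)\,D(\delta/\kappa)\sum_{c_\theta\in\tau}\int|F_\theta|^2w.$$

Combining this with (9), (10) and (12) gives
$$D(\delta)\le C_\kappa\delta^{-\epsilon}+C\kappa^{-\epsilon/2}\log(1/\kappa)\,D(\delta/\kappa),$$
where $C$ is independent of $\kappa$. Choose $\kappa$ so that $C\kappa^{\epsilon/2}\log(1/\kappa)\le\frac12$, and iterate. ∎

**Proof of Theorem A.** The case $p=2$ is Plancherel. Let $p>2$, $s=(p/2)'\ge n$, and $\mathcal S=(\sum|F_\theta|^2)^{1/2}$.

Tile $\mathbb R^n$ by cubes $P$ of side $\delta^{-2}$. Since $\phi_PF$ has Fourier support of bounded diameter, Bernstein's inequality and duality give
$$\|\phi_PF\|_p^2\lesssim\sup_V\int|\phi_PF|^2V,$$
where $V$ ranges over step functions with $\|V\|_s=1$.

Apply Proposition 1 to $V^{s/n}$, and raise the resulting $W$ to the power $n/s$. This gives a weight $w\ge V$ whose $L^s$ norm on every cube of side $\delta^{-2}$ is $O(\log(2/\delta))$. Theorem 6, applied to the family $(\phi_PF_\theta)$, and Hölder's inequality give
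$$\|F\|_{L^p(P)}^2\lesssim\delta^{-2\epsilon}\big\|\,|\phi_P|^{1/2}\mathcal S\big\|_p^2 .$$
Raise this to the power $p/2$ and sum over $P$. ∎

**Proof of Corollary C.** The dyadic piece of the multiplier on which $\sigma-h\sim\delta^2$ has the form $\delta^{2\lambda}m$, with $m=\sum m_\theta$ a sum over $\delta$-caps. The kernel of $m_\theta$ is $L^1$-normalized and decays rapidly off the ellipsoid $U_\theta$, defined as in (13) with $\delta$ in place of $\kappa$.

Let $f_\theta$ be smooth Fourier projections of $f$ to $O(\delta)$-balls, with $m_\theta(D)f=m_\theta(D)f_\theta$. Then $\sum|f_\theta|^2\lesssim|f|^2*\eta_{1/\delta}$. By Theorem 6, (W1), and $W_{U_\theta}\lesssim w_{1/\delta}$,
$$\int|m(D)f|^2w\lesssim\delta^{-\epsilon}\sum_\theta\int|f_\theta|^2W_{U_\theta}\lesssim\delta^{-\epsilon}\int|f|^2w,$$
where the first step also uses (4).

By Proposition 1, $\|m(D)f\|_{p_n}\lesssim\delta^{-\epsilon}\|f\|_{p_n}$ for $f$ supported in a cube of side $\delta^{-3}$. The kernel of $m(D)$ has $L^1$ norm $O(1)$ outside $\delta^{-3}B$, so the bound holds for all $f$.

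Interpolate with the $L^2$ bound $O(1)$ and the $L^\infty$ bound $O(\delta^{-d})$. Then sum over $\delta$, and use duality for $p<2$. ∎

## 6. A weighted extension estimate

Put
$$\mathcal Ef(x,t)=\int f(\xi)e^{2\pi i(x\cdot\xi+th(\xi))}d\xi,\qquad \mathcal K_Rw(\xi)=\sup_x\int_{-R}^Rw(x-t\nabla h(\xi),t)\,dt .$$
Fix a Schwartz function $\varphi$ with $|\varphi|\ge1$ on $[-2,2]$ and $\operatorname{supp}\hat\varphi\subset[-\frac12,\frac12]$.

For $k\ge2$, let $\mathcal P_k$ be the set of real polynomials $h$ on $\mathbb R^2$ of degree at most $k$ that vanish to second order at $0$ and satisfy
$$\Big\|D^2h(\xi)-\begin{pmatrix}0&1\\1&0\end{pmatrix}\Big\|\le\frac1{100}\qquad\text{for }|\xi|\le100.$$

**Theorem 7.** Suppose that $h$ satisfies (1), or that $n=3$ and $h\in\mathcal P_k$. For $f$ supported in the unit ball, $R\ge1$ and $W\in\mathcal W_n$,
$$\int|\varphi(t/R)\,\mathcal Ef|^2w\le CR^\epsilon\int|f|^2\,\mathcal K_Rw.\tag{14}$$
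The constant depends only on $n$, $\epsilon$, and $\Lambda$ or $k$.

For a set $S\subset\mathbb R^d$, write $F_S=\varphi(t/R)\,\mathcal E(f1_S)$.

### Proof when $h$ satisfies (1)

Use cubes $\theta$ of side $\delta=R^{-1/2}$. By (4), (W1) and Plancherel in $x$,
$$\int|F_\theta|^2w\lesssim\log(2R)\,R\,\|f1_\theta\|_2^2\,\sup_xW_{U_\theta}(x,0).$$
For $\xi\in\theta$ and $|t|\le R$, the point $(x-t\nabla h(\xi),t)$ lies in $(x,0)+CU_\theta$. Hence $R\sup_xW_{U_\theta}(x,0)\lesssim\mathcal K_Rw(\xi)$. Now apply Theorem 6. ∎

### Proof when $h\in\mathcal P_k$

As in [DW, GMO2], strips along which the surface is nearly straight must be rescaled separately. Constants may now depend on $k$.

Let $D(R)$ be the best constant that can replace $CR^\epsilon$ in (14), over $\mathcal P_k$ and over all scales in $[1,R]$. As in the previous case,
$$\int|F_S|^2w_R\lesssim\int_S|f|^2\mathcal K_Rw.\tag{15}$$
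So $D(R)\lesssim R^9$ by (W1).

Take small constants $\beta$, $\mu=\beta^k$ and $\kappa\ll\mu^3$, and let $R$ be large in terms of them.

*Step 1: rescaling.* Call a line with unit direction $u$ *null* if it meets $5B$ and $|\partial_u^2h|\le\beta$ on its intersection with $10B$. A *strip* is the part of $2B$ within distance $C_0\beta$ of a null line, where $C_0$ is a large absolute constant. We claim that
$$\int|F_S|^2w\lesssim\log(1/\lambda)\,D(\lambda R)\int_S|f|^2\mathcal K_Rw\tag{16}$$
in each of two cases:

* $S$ lies within $O(\beta)$ of a strip, and $\lambda=\beta$;
* $S$ lies in a square of side $O(\rho)$, with $\rho\in\{\beta,\kappa\}$, and $\lambda=\rho^2$.

For a strip, take orthonormal coordinates $(s,r)$ in which the null line is $r=0$, and subtract from $h$ its tangent plane at the origin. Put $h'(s,r)=\beta^{-1}h(s,\beta r)$. On a fixed disc containing the rescaled set, $|D^2h'|\lesssim1$ and $\det D^2h'\le-\frac12$. For a square, parabolic rescaling gives the same bounds.

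Since $h'$ is a polynomial of degree at most $k$, its third derivatives are also bounded. Cut the rescaled set into $O(1)$ small pieces. On each piece, a further affine change with bounded distortion puts the phase in $\mathcal P_k$, with time scale at most $\lambda R$.

Both sides of (14) acquire the same Jacobian factor under these changes. The new unit ball corresponds to an ellipsoid $U$ with $cB\subset U\subset C\lambda^{-C}B$. Replace $w$ by $W_U$ using (4), apply the definition of $D$, and use $W_U\lesssim w$. This proves (16).

*Step 2: a family of regions.* Choose a maximal $\beta$-separated family of null lines, measuring distance inside $10B$. Let $\mathcal R$ consist of their strips and of the squares of a $\beta$-grid.

If such a strip passes through $\xi$, its direction satisfies $|\partial_u^2h(\xi)|\lesssim\beta$. So $u$ is within $O(\beta)$ of one of the two null directions of $D^2h(\xi)$. Hence $\mathcal R$ has overlap $O(1)$, independently of $\beta$.

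Tile the plane by $\kappa$-squares $\tau$. Replace each member of $\mathcal R$ by the union of the $\tau$ whose centres it contains. Let $\mathcal R^*$ be the family of all nonempty intersections of members of $\mathcal R$. It also has overlap $O(1)$, so (16) gives
$$\sum_{S\in\mathcal R^*}\int|F_S|^2w\lesssim\log(1/\beta)\,D(\beta R)\int|f|^2\mathcal K_Rw.\tag{17}$$

*Step 3: the broad part.* Define $\gamma$, $v_\gamma$, $\operatorname{Br}$, the cubes $Q$ and the narrow squares as in the proof of Theorem 6, using only squares that meet the unit ball. The set $\operatorname{supp}\widehat F_\gamma$ is $(v_\gamma,K,R)$-flat. By (10), Proposition 5 and (15), any selection of non-narrow squares on each $Q$ contributes at most $C_\kappa R^\epsilon\int|f|^2\mathcal K_Rw$ in total.

*Step 4: degenerate narrow squares.* Fix $Q$ and $a$. The squares assigned to $a$ satisfy (11). Use orthonormal coordinates $(s,r)$ with $s$ along $u$, and put $g=h_s-c$. Call such a square *degenerate* if $|h_{ss}(c_\tau)|\le\mu$. We claim that the degenerate squares are covered by $O(1)$ members of $\mathcal R$.

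Suppose there is one. The definition of $\mathcal P_k$ then gives $|g_r|\ge\frac12$ and $|g_s|\le\frac1{25}$ on $100B$. So $\{g=0\}$ contains a graph $r=r(s)$ over $|s|\le3$, with $|r'|\le2|h_{ss}|$.

Every degenerate square lies within $O(\kappa)$ of the part of this graph where $|h_{ss}|\le2\mu$. That part is semialgebraic of bounded complexity, so it consists of $O(1)$ arcs or points.

An arc of $s$-length at most $\beta$ is covered, together with its $\beta$-neighbourhood, by $O(1)$ grid squares.

On a longer arc we have $r(s)=r_0+O(\mu)$. So the polynomial $h_{ss}(\cdot,r_0)$, of degree at most $k-2$, is $O(\mu)$ on an interval of length $\beta$. For $|s|\le10$ it is therefore $O(\mu\beta^{2-k})=O(\beta^2)$. Thus $r=r_0$ is a null line, and one member of $\mathcal R$ covers the squares near the arc. This proves the claim.

*Step 5: the other narrow squares.* Group the nondegenerate squares assigned to $a$ by a grid of side $\mu^3$. There are $O_\beta(1)$ groups.

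Near each group, $h_{ss}$ has constant sign and $|h_{ss}|\ge\mu/2$. So $g=0$ defines $s=s(r)$ there, with $|s'|\lesssim1/\mu$. The function $\tilde h(r)=h(s(r),r)-cs(r)$ satisfies
$$\tilde h''=\det D^2h/h_{ss}.$$
This has constant sign and size $\sim_\beta1$. Extend $\tilde h$ to $\mathbb R$ with the same bounds.

The proof of (12) now applies, using Theorem 6 in the plane (after a reflection if $\tilde h''<0$). For any set $\mathcal T$ of nondegenerate squares assigned to $a$, it gives
$$\int_Q\Big|\sum_{\tau\in\mathcal T}F_\tau\Big|^2w\le C_\beta\,\kappa^{-\epsilon}\sum_\tau\int|\phi_QF_\tau|^2w.\tag{18}$$

*Step 6: the recursion.* Let $\Omega_Q$ be the union of the $O(A)$ regions found in Step 4. By inclusion–exclusion,
$$|F_{\Omega_Q}|^2\lesssim\sum_{S\in\mathcal R^*}|F_S|^2,$$
and the right side does not depend on $Q$. Every square outside $\Omega_Q$ is either non-narrow or covered by (18). Sum over $Q$, and use Step 3, (16) and (17):
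$$D(R)\le C_\kappa R^\epsilon+C\log(1/\beta)\,D(\beta R)+C_\beta\,\kappa^{-\epsilon}\log(1/\kappa)\,D(\kappa^2R).$$
Here $C$ depends only on $k$ and $\epsilon$.

First choose $\beta$ so that $C\beta^\epsilon\log(1/\beta)\le\frac14$. Then choose $\kappa$ so that $C_\beta\kappa^\epsilon\log(1/\kappa)\le\frac14$. Induction on $R$ gives $D(R)\lesssim R^\epsilon$. ∎

## 7. Proof of Theorem B

### The local estimate

Let $h$ and $f$ be as in Theorem 7. We show that
$$\|\mathcal Ef\|_{L^{p_n}(RB)}\lesssim R^\epsilon\|f\|_{p_n}.\tag{19}$$

We may take $R$ large. By local constancy and duality, up to an error $O(\|f\|_1)$, it suffices to bound $\int|\mathcal Ef|^2V$ for step functions $V$ supported in $2RB$ with $\|V\|_n=1$. Such a $V$ is at most $1$.

Take $W$ from Proposition 1, and replace it by $\min(W,\,CR(R^2+|Y|^2)^{-1/2})$. The conclusions of Proposition 1 persist, and now also $w(z)\lesssim R/|z|$. By (14) and Hölder's inequality, it remains to prove
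$$\|\mathcal K_Rw\|_{L^n(|\xi|\le1)}\lesssim(\log R)^2.\tag{20}$$

Segments with $|x|\ge R^2$ contribute $O(1)$ to the supremum defining $\mathcal K_Rw$.

Let $|x|<R^2$ and $T\in[R^3,2R^3]$, and put $z=(-T\nabla h(\xi),T)$. The segment $\{(x-t\nabla h(\xi),t):|t|\le R\}$ lies within $O(1)$ of the line joining $(x,0)$ to $z$. Apply (W3) to a tube around that line, centred at $z$, of radius $O(1)$ and length $O(R^3)$. This gives
$$\mathcal K_Rw(\xi)\lesssim1+R^3(\log R)\,w(-T\nabla h(\xi),T).$$

Raise this to the power $n$, average in $T$, and integrate in $\xi$. Since $\nabla h$ is bi-Lipschitz, the map $(\xi,T)\mapsto z$ is injective with Jacobian $\sim R^{3d}$. Hence
$$\|\mathcal K_Rw\|_{L^n(|\xi|\le1)}\lesssim1+(\log R)\|w\|_{L^n(CR^3B)}\lesssim(\log R)^2 .$$
This proves (20), and therefore (19).

### General surfaces

A small piece of a $C^2$ hypersurface with definite second fundamental form is, after a rigid motion, the graph of a function that extends to satisfy (1). So (19) holds for it. This also covers positive Gaussian curvature in $\mathbb R^3$.

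Now let $h$ be a smooth function of two variables with $\det D^2h<0$. Cut its domain into $O(R^{2/(k+1)})$ squares of side $R^{-1/(k+1)}$. On each square, $h$ differs by $O(1/R)$ from its Taylor polynomial $P$ of degree $k$. An affine change with distortion $O_{h,k}(1)$ puts $P$ in $\mathcal P_k$. For $f$ supported in the square,
$$\mathcal E_hf=\sum_{j\ge0}\frac{(2\pi it)^j}{j!}\,\mathcal E_P\big((h-P)^jf\big).$$
So (19) for $P$ implies (19) for $h$ on that square. Summing over the squares costs at most $O(R^{2/(k+1)})$, and $k$ is arbitrary. Thus (19) holds for $h$.

### Removing the loss

We use Tao's $\epsilon$-removal lemma [Ta]; see [K] for general surfaces. It states that if (19) holds for every $\epsilon>0$, and the surface measure has Fourier decay of some positive order, then $\|\mathcal Ef\|_p\lesssim\|f\|_p$ for every $p>p_n$.

For a smooth cutoff $\chi$, the decay $|\mathcal E\chi(z)|\lesssim|z|^{-1/2}$ holds in both cases. It follows from van der Corput's second derivative test when $|t|\gtrsim|x|$, and from one integration by parts otherwise. Both need only $h\in C^2$. A partition of unity completes the proof. ∎

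## References

[A1] S. Alesker, *Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables*, Bull. Sci. Math. 127 (2003).

[A2] S. Alesker, *Quaternionic Monge–Ampère equations*, J. Geom. Anal. 13 (2003).

[Bł] Z. Błocki, *Estimates for the complex Monge–Ampère operator*, Bull. Polish Acad. Sci. Math. 41 (1993).

[BG] J. Bourgain and L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[BMV] S. Buschenhenke, D. Müller and A. Vargas, *Fourier restriction for smooth hyperbolic 2-surfaces*, Math. Ann. 387 (2023).

[D] J.-P. Demailly, *Mesures de Monge–Ampère et caractérisation géométrique des variétés algébriques affines*, Mém. Soc. Math. France 19 (1985).

[DW] C. Demeter and S. Wu, *Restriction and decoupling estimates for the hyperbolic paraboloid in $\mathbb R^3$*, preprint (2025).

[E] *OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective*, arXiv:2611.30274.

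[G] L. Guth, *Restriction estimates using polynomial partitioning II*, Acta Math. 221 (2018).

[GMO1] L. Guth, D. Maldague and C. Oh, *Small cap decoupling for the paraboloid in $\mathbb R^n$*, arXiv:2307.06445.

[GMO2] L. Guth, D. Maldague and C. Oh, *$\ell^2$ decoupling theorem for surfaces in $\mathbb R^3$*, preprint (2024).

[K] J. Kim, *Some remarks on Fourier restriction estimates*, preprint (2017).

[O] OpenAI, *Local smoothing for the Euclidean wave equation*, manuscript, October 25, 2026.

[S] *The square function estimates for cones in arbitrary dimensions and elliptic quadrics*, arXiv:2611.07085.

[Ta] T. Tao, *The Bochner–Riesz conjecture implies the restriction conjecture*, Duke Math. J. 96 (1999).

[Te] F. Temur, *The square function estimate for the cone in four dimensions*, arXiv:2610.12681.

[W] X. Wang, *Restriction estimates using multilinear Kakeya*, arXiv:2610.17752.

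[WW] H. Wang and S. Wu, *Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities*, arXiv:2411.08871.
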